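\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmMain}{Theorem \ref{thmMain}}
\newtheorem*{corRel}{Corollary \ref{corRel}}
\newtheorem*{corGroups}{Corollary \ref{corGroups}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\wt}{\widetilde}
\newcommand{\EE}{\mathcal{E}}
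\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\newcommand{\statementMain}{Let $X$ be the presentation complex of
$$\langle a,b,c \mid a=[b,c],\ b=[c,a],\ c=[a,b]\rangle,$$
with $C_3$ permuting the generators cyclically, and let $X_m$ be the wedge of $m\geq 0$ copies of $X$. Each $X_m$ is $C_3$-simple homotopy equivalent to a point, but no two of them are related by an equivariant $3$-deformation. In particular $X$ does not $3$-deform equivariantly to a point.}

\newcommand{\statementRel}{Let $A$ be the presentation complex of $\langle u\mid u^3\rangle$. There is a $2$-complex $K=A\cup e^1\cup e^2$ such that $A\hookrightarrow K$ is a simple homotopy equivalence and $K$ does not $3$-deform to $A$ relative to $A$. The finite $2$-complexes which contain $A$ as a simple deformation retract fall into infinitely many classes under $3$-deformations relative to $A$.}

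\newcommand{\statementGroups}{Conjecture \ref{conjEq} fails for every finite group having an element of order $3$ which is not conjugate to its inverse.}

\title{A counterexample to the equivariant Andrews--Curtis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an action of the cyclic group of order $3$ on a finite contractible $2$-complex which is equivariantly simple homotopy equivalent to a point and admits no equivariant $3$-deformation to a point.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A\hookrightarrow K$ be a simple homotopy equivalence of finite connected complexes with $\dim(K-A)\leq n$. A theorem of C.T.C. Wall \cite{Wall} says that, for $n\geq 3$, one can deform $K$ to $A$ by expansions and collapses of dimension at most $n+1$ which leave $A$ untouched. For $n=2$ the proof needs cells of dimension $4$. The assertion that dimension $3$ suffices when $A$ is a point is the stable form of the conjecture of James Andrews and Morton Curtis \cite{AC}. By a result of Perrin Wright \cite{Wright}, it says that every balanced presentation of the trivial group can be trivialized by Andrews--Curtis moves and stabilizations. The conjecture is still open; see \cite{Dynnikov,FM,Lackenby} for recent work and \cite[Section 4.1]{HM} for its generalizations.

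What has been missing is an invariant of $3$-deformations that is finer than the simple homotopy type. Finite and soluble quotients of the free group cannot detect a counterexample \cite{BLM,Guyot}. Jonathan Barmak \cite{Barmak} separated two presentations of $\Z^2$ with the same simple homotopy type, by an argument which does not allow stabilization. The recent counterexamples to Wall's $D(2)$ problem \cite{OpenAI,BBMN} concern the existence of a $2$-complex in a homotopy type, and not the deformations between two of them.

The same question arises for group actions. Iv\'an Sadofschi Costa \cite{SC} proved that $A_5$ fixes a point of any finite contractible $2$-complex on which it acts, and this was later extended to all finite groups \cite{SCI,PSC}. One would next like to deform the complex equivariantly to a fixed point. Equivariant Whitehead torsion is an obstruction, and the Andrews--Curtis conjecture takes the following form.

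\begin{conjecture}[Equivariant Andrews--Curtis conjecture]\label{conjEq}
Let $G$ be a finite group. A finite $2$-dimensional $G$-complex which is $G$-simple homotopy equivalent to a point $3$-deforms equivariantly to a point.
\end{conjecture}

For $G=1$ this is the stable conjecture. We have not seen the equivariant formulation stated separately in print. For actions which are free away from one vertex it would follow from the case $n=2$ of Wall's theorem. We show that it is false. Our convention is $[x,y]=x^{-1}y^{-1}xy$.

\begin{thmMain}
\statementMain
\end{thmMain}

So this balanced presentation of the trivial group cannot be trivialized by moves that respect its symmetry, however many stabilizations are allowed. As a consequence, the statement of Wall's theorem given above is false for $n=2$.

\begin{corRel}
\statementRel
\end{corRel}

Inducing the action to larger groups gives further examples, such as $A_4$ and all groups whose order is odd and divisible by $3$.

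\begin{corGroups}
\statementGroups
\end{corGroups}

The method comes from \cite{SC}: let the generators range over a moduli of quaternionic representations, find one nondegenerate solution of the relations explicitly, and use a degree argument to force another. That idea goes back to Gerstenhaber and Rothaus \cite{GR} and to Howie \cite{Howie}. Here the symmetry itself is one of the parameters. We replace it by a rotation whose angle grows from $0$ to $2\pi/3$ and count the solutions that appear on the way. If $X$ could be deformed equivariantly to a point, they would cancel in pairs. But up to conjugation there is exactly one, an icosahedral representation at the angle $2\pi/5$.

The closest use of a degree for $2$-dimensional pairs that we know is due to Rothaus \cite{Rothaus}, who showed that some nonzero Whitehead torsions are not realized by such pairs (see also \cite{Cohen}). In our examples the torsion is zero. Counting $\SU(2)$-representations as the angle of a meridian varies, while keeping track of the Alexander polynomial, is familiar from Casson-type invariants of knots \cite{Lin,Herald,HK}.

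Section \ref{secDef} fixes the terminology and introduces the example. In Section \ref{secRed} we turn equivariant $3$-deformations into algebraic moves. Section \ref{secModuli} describes the representations, and Section \ref{secDegree} defines the count and proves that it is invariant under the moves. We compute it for the example in Section \ref{secQuat} and deduce the results above in Section \ref{secFinal}.\medskip

\textbf{Note.} The non-equivariant Andrews--Curtis conjecture is not settled here, and neither is its generalization to two simple homotopy equivalent $2$-complexes with no subcomplex held fixed. We make no claim about whether $X$ $3$-deforms to a point once the action is forgotten.

\section{Equivariant deformations}\label{secDef}

All complexes are finite CW complexes, given together with their attaching maps. In a \emph{$G$-complex} the group permutes the cells compatibly with these maps, and the stabilizer of a cell fixes it pointwise.

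\begin{definition}
Let $Y$ be a $G$-complex, and let $e$ and $f$ be open cells of dimensions $n$ and $n-1$ with the same stabilizer. Suppose that $Y'=Y-(Ge\cup Gf)$ is a subcomplex, and that the attaching map of $e$ sends an open disc in $S^{n-1}$ homeomorphically onto $f$ and the complement of this disc into $Y'$. Then passing from $Y$ to $Y'$ is a \emph{collapse} of dimension $n$, and the inverse operation is an \emph{expansion}. We write $Y\searrow Y'$ and $Y'\nearrow Y$ for sequences of these operations.

Two $G$-complexes are \emph{$G$-simple homotopy equivalent} if they are joined by a finite sequence of collapses and expansions. The sequence is an \emph{equivariant $3$-deformation} if all its steps have dimension at most $3$. A deformation is \emph{relative to} a subcomplex $A$ if no cell of $A$ is ever removed.
\end{definition}

We need the following case of equivariant simple homotopy theory.

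\begin{theorem}[\cite{Illman,Luck}]\label{thmIllman}
Let $Y$ be a contractible $G$-complex on which $G$ acts freely away from a fixed vertex $*$. Then $Y$ is $G$-simple homotopy equivalent to a point if and only if the torsion of the based acyclic $\Z G$-complex $C_*(Y,*)$ vanishes in $\mathrm{Wh}(G)$.
\end{theorem}

From now on $C=C_3=\langle u\mid u^3\rangle$. Put $\Gamma_k=C*F(y_1,\ldots,y_k)$ and let $N_k$ be the normal closure of $y_1,\ldots,y_k$ in $\Gamma_k$. It is a free group with basis $\{u^ny_iu^{-n}: n=0,1,2,\ 1\leq i\leq k\}$.

\begin{definition}
A \emph{system} of size $k\geq 0$ is a tuple $w=(w_1,\ldots,w_k)$ whose normal closure in $\Gamma_k$ is $N_k$. We denote by $X(w)$ the complex of the presentation with generators $u^ny_iu^{-n}$ and relators $u^nw_iu^{-n}$. This is a balanced presentation of the trivial group, so $X(w)$ is a contractible $C$-complex.
\end{definition}

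\begin{definition}\label{defMoves}
Two systems are \emph{equivalent} if they are joined by a finite sequence of the following moves and their inverses.
\begin{itemize}
\item[(M1)] Replace one $w_i$ by $w_i^{-1}$, by $w_iw_j$ with $j\neq i$, or by $gw_ig^{-1}$ with $g\in\Gamma_k$.
\item[(M2)] Apply to all the $w_i$ an automorphism which sends one $y_j$ to $\alpha y_j^{\pm1}\beta$ and fixes $u$ and the other generators. Here $\alpha$ and $\beta$ are words not involving $y_j$, and $\alpha\beta\in N_k$.
\item[(M3)] \emph{Stabilize}, that is, add a generator $y_{k+1}$ and the entry $w_{k+1}=y_{k+1}$.
\end{itemize}
\end{definition}

Permutations of the entries, and of the generators, are compositions of these moves.

Our example has size one. With $a=y$, $b=uyu^{-1}$ and $c=u^2yu^{-2}$, it is
$$r(u,y)=(bc)^{-1}cba=[c,b]\,a.$$
Cyclically symmetric presentations of the trivial group have been studied in \cite{EHT,EH}. This one is not new, and we include a proof of its triviality for completeness.

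\begin{lemma}\label{lemTrivial}
The group $\langle a,b,c\mid bc=cba,\ ca=acb,\ ab=bac\rangle$ is trivial.
\end{lemma}
\begin{proof}
Write $x^g=g^{-1}xg$. The last two relations give
$$c^a=cb,\qquad a^c=ab^{-1},\qquad a^b=ac,\qquad b^a=bc^{-1}.$$
Hence $a^{bc}=(ac)^c=ab^{-1}c$ and $a^{cba}=(acb^{-1})^a=acbcb^{-1}$. These elements are equal, so $cb=bcbc=(cba)bc$ and therefore $abc=1$. On the other hand $abc=acba=ca^2$. Thus $c=a^{-2}$ and $b=a$, so the group is cyclic. It is also perfect, because each generator is a commutator.
\end{proof}

It follows that $r^{(m)}=(r(u,y_1),\ldots,r(u,y_m))$ is a system, and $X(r^{(m)})$ is the complex $X_m$ of the introduction.

\section{A reduction}\label{secRed}

In this section we prove the equivariant analogue of the half of Wright's theorem \cite{Wright} that we need. The argument follows the non-equivariant one (see also \cite{HM}).

Let $Y$ be a contractible $C$-complex of dimension at most $2$ whose fixed point set is a vertex $*$. The preimage $\TT$ of a maximal tree of $Y^{(1)}/C$ is an invariant maximal tree of $Y^{(1)}$. Each oriented edge $e$ outside $\TT$ determines a loop $y_e$ at $*$. Choosing one such edge in each orbit identifies $\pi_1(Y^{(1)},*)\rtimes C$ with some $\Gamma_k$. Since $\chi(Y)=1$, there are $k$ orbits of $2$-cells, and the attaching loops of orbit representatives form a system. We call it a \emph{system of $Y$}.

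\begin{lemma}\label{lemChoices}
Any two systems of $Y$ are equivalent.
\end{lemma}
\begin{proof}
Changing the representative, orientation or base path of a $2$-cell is a move (M1). Changing the representative or orientation of an edge is a move (M2).

Any two maximal trees of $Y^{(1)}/C$ are joined by exchanges of one edge. So it remains to consider $\TT'=(\TT-Ce)\cup Cf$. A reduced path in $\TT'$ starting at $*$ embeds in the quotient graph, and so it contains at most one edge of $Cf$. For exactly one endpoint of $e$, the path from $*$ contains such an edge. Therefore the new generator $y'_e$ has the form $u^ny_f^{\pm1}u^{-n}$. Every other new generator is $y'_g=\alpha y_g\beta$, where each of $\alpha$ and $\beta$ is trivial or of that same form. This change of basis is a composition of moves (M2).
\end{proof}

\begin{proposition}\label{propReduction}
If $X(w)$ and $X(w')$ are related by an equivariant $3$-deformation, then $w$ and $w'$ are equivalent.
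\end{proposition}
\begin{proof}
Replace every complex $Y$ of the deformation by $Y/Y^C$. A step involving fixed cells does not change this quotient, and a step involving free cells is still a collapse or an expansion. So we may assume that $C$ always acts freely away from a single vertex.

A sequence $P\searrow Q\nearrow R$ can be replaced by $P\nearrow P\cup_QR\searrow R$. Also, an expansion of dimension at most $2$ can be performed before an expansion of dimension $3$ that precedes it. Hence we may assume that the deformation has the form
$$X(w)\nearrow Y\nearrow Z\searrow Y'\searrow X(w'),$$
where the outer arrows consist of steps of dimension at most $2$ and the inner ones of steps of dimension $3$.

An expansion of dimension $1$ does not change the system, if the new edges are added to the tree. An expansion of dimension $2$ adds a generator $y_{k+1}$ and an entry conjugate to $y_{k+1}^{\pm1}v$ with $v\in N_k$. Up to moves (M1) and (M2), this is a stabilization. By Lemma \ref{lemChoices}, it remains to prove that $Y$ and $Y'$ have equivalent systems.

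We use induction on the number of orbits of $3$-cells of $Z$. Suppose that $Z\searrow Y'$ begins by removing $Ce$ and $Cg$, and let $Z'=Z-(Ce\cup Cg)$. In the sequence $Z\searrow Y$, the cell $e$ is removed together with some $2$-cell $f$. If $Cf=Cg$, the other steps of that sequence give $Z'\searrow Y$ and the induction hypothesis applies.

Otherwise $g$ lies in $Y$, since it meets the boundary of no $3$-cell outside $Ce$. Put $B=Y-Cg$. The other steps now give $Z'\searrow B\cup Cf$, so by induction $B\cup Cf$ and $Y'$ have equivalent systems. The stage of $Z\searrow Y$ reached just after removing $Ce$ and $Cf$ has the form $B^+\cup Cg$, with $B^+\searrow B$. The attaching map of $e$ sends two disjoint open discs of $S^2$ homeomorphically onto $f$ and $g$, and the rest of $S^2$ into $B^+$. Deleting smaller closed discs leaves an annulus, which shows that the attaching loops of $f$ and $g$ are freely homotopic in $B^+$, up to orientation. They are then freely homotopic in $B$ as well. So the entry given by $f$ is conjugate to the entry given by $g$, or to its inverse, modulo the normal closure of the other entries. Thus the systems of $B\cup Cf$ and $Y=B\cup Cg$ differ by moves (M1).
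\end{proof}

\section{A moduli of representations}\label{secModuli}

To let the symmetry vary, we drop the relation $u^3=1$. Let $\wt\Gamma_k=F(u,y_1,\ldots,y_k)$ and let $\wt N_k$ be the normal closure of the $y_i$ in $\wt\Gamma_k$. It is free on the elements $u^ny_iu^{-n}$ with $n\in\Z$. Its abelianization is a free $\Z[t^{\pm1}]$-module with basis $y_1,\ldots,y_k$, where $t$ acts as conjugation by $u$.

\begin{definition}
A \emph{lift} of a system $w$ is a tuple $\wt w$ in $\wt N_k$ which maps to $w$. Its \emph{matrix} $J_{\wt w}(t)$ has as $i$-th row the class of $\wt w_i$ in the abelianization of $\wt N_k$. The lift is \emph{good} if $\det J_{\wt w}(t)=\pm t^n$ for some $n\in\Z$. A good lift is \emph{normalized} if setting $u=1$ turns it into $(y_1,\ldots,y_k)$.
\end{definition}

The words that define $r^{(m)}$ are a normalized lift, with matrix the identity. We denote this lift by $\wt r^{(m)}$.

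The moves of Definition \ref{defMoves} make sense in $\wt\Gamma_k$, with $\wt N_k$ in place of $N_k$. They multiply $\det J$ by units of $\Z[t^{\pm1}]$, so they take good lifts to good lifts.

\begin{lemma}\label{lemLift}
Let $\wt w$ and $\wt w'$ be good lifts of equivalent systems. After stabilizing both of them, $\wt w$ can be taken by moves \textup{(M1)} and \textup{(M2)} to a good lift $\wt v$ of the same system as $\wt w'$.
\end{lemma}
\begin{proof}
Stabilize all the systems in the given sequence of moves to a common size. Then only moves (M1) and (M2) remain, and each of them lifts to $\wt\Gamma_k$. For (M2), we multiply the lift of $\beta$ by a power of $u^3$ so that the lift of $\alpha\beta$ lies in $\wt N_k$.
\end{proof}

\begin{lemma}\label{lemKernel}
Every element of the kernel of $\wt N_k\to N_k$ is a product of elements
\begin{equation}\label{eqFactor}
\gamma\; y_j^{-1}u^{3\varepsilon}y_ju^{-3\varepsilon}\;\gamma^{-1},\qquad \gamma\in\wt\Gamma_k,\quad \varepsilon=\pm1 .
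\end{equation}
\end{lemma}
\begin{proof}
The group $N_k$ is obtained from $\wt N_k$ by identifying $u^ny_ju^{-n}$ with $u^{n+3}y_ju^{-n-3}$. So the kernel is the normal closure in $\wt\Gamma_k$ of the elements $y_j^{-1}u^{3}y_ju^{-3}$. The inverse of such an element is conjugate to $y_j^{-1}u^{-3}y_ju^{3}$.
\end{proof}

Write quaternions as $z+\xi\jj$ with $z,\xi\in\C=\R+\R\ii$. Let $S^3$ be the group of unit quaternions and let $T=S^3\cap\C$. We have
$$e^{\ii\theta}(z+\xi\jj)e^{-\ii\theta}=z+e^{2\ii\theta}\xi\jj .$$
The circle $T$ acts by conjugation on $M=(S^3)^k$, with fixed point set $T^k$. The quotient $T/\{\pm1\}$ acts freely on $M-T^k$. We write $1$ for the identity of $M$.

Let $\EE_k$ be the space, with the $C^1$ topology, of $T$-equivariant $C^1$ maps $F\colon M\to M$ which restrict to a group automorphism of $T^k$. The tangent space of $M$ at $1$ is $(\R\ii)^k\oplus(\C\jj)^k$. By equivariance, the derivative of $F\in\EE_k$ at $1$ preserves this splitting. It is invertible on the first summand, and on the second it is given by a complex $k\times k$ matrix, which we call $D(F)$.

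Our moduli is $[0,\pi/3]\times M$. The point $(\theta,q)$ stands for the representation
$$\wt\Gamma_k\to S^3,\qquad u\mapsto e^{\ii\theta},\qquad y_j\mapsto q_j .$$
We denote the image of a word $\gamma$ by $\gamma(\theta,q)$. A lift $\wt w$ defines maps
$$W_\theta\colon M\to M,\qquad W_\theta(q)=(\wt w_1(\theta,q),\ldots,\wt w_k(\theta,q)).$$

\begin{proposition}\label{propModuli}
Let $\wt w$ be a good lift. Then $W_\theta\in\EE_k$ and $D(W_\theta)=J_{\wt w}(e^{2\ii\theta})$, which is invertible. For $\theta=0$ and $\theta=\pi/3$ we have $W_\theta^{-1}(1)=\{1\}$.
\end{proposition}
\begin{proof}
The map $W_\theta$ is equivariant because $T$ commutes with $e^{\ii\theta}$. On $T^k$ it is given by the matrix $J_{\wt w}(1)\in\GL_k(\Z)$. For $\gamma\in\wt N_k$ we have $\gamma(\theta,1)=1$, and the derivative of $\gamma(\theta,-)$ at $1$ is additive in $\gamma$. Conjugating $\gamma$ by $u$ multiplies the $\C\jj$ component of this derivative by $e^{2\ii\theta}$. This gives the formula for $D(W_\theta)$.

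If $\theta\in\{0,\pi/3\}$, then $u^3$ is sent to $\pm1$, so the representation $(\theta,q)$ induces a homomorphism $N_k\to S^3$. If moreover $W_\theta(q)=1$, this homomorphism kills all conjugates of the $w_i$. It is then trivial, and so $q=1$.
\end{proof}

\section{A degree argument}\label{secDegree}

\begin{definition}
A \emph{path} is a continuous map $W\colon[s_0,s_1]\to\EE_k$, $s\mapsto W_s$, such that $W_s^{-1}(1)=\{1\}$ for $s=s_0$ and $s=s_1$. It is \emph{regular} if $D(W_s)$ is invertible for every $s$. Homotopies of paths are taken in $\EE_k$ and keep the endpoints fixed.
\end{definition}

For a regular path consider the set of nontrivial solutions
$$\ZZ(W)=\{(s,q): W_s(q)=1,\ q\neq1\}.$$
The derivatives of the $W_s$ at $1$ are invertible, so $1$ has a neighbourhood in $M$ which contains no other solution for any $s$. Hence $\ZZ(W)$ is compact. It is contained in $\Omega=(s_0,s_1)\times(M-T^k)$, and $\Omega/T$ is an oriented manifold of dimension $3k$. Near $\ZZ(W)$, the imaginary parts of the coordinates of $W$ define an equivariant map to $\R^{3k}$. This is a section of an oriented vector bundle of rank $3k$ over a neighbourhood of $\ZZ(W)/T$ in $\Omega/T$, and its zero set is $\ZZ(W)/T$.

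\begin{definition}
The \emph{degree} $\deg W\in\Z$ of a regular path is the intersection number of this section with the zero section. For $k=0$ the degree is $0$. If $\wt w$ is a good lift, $\deg\wt w$ is the degree of the regular path $(W_\theta)_{0\leq\theta\leq\pi/3}$ of Proposition \ref{propModuli}.
\end{definition}

The usual properties of intersection numbers give the following.
\begin{itemize}
\item[(D1)] The degree is invariant under homotopies through regular paths. (The set of nontrivial solutions of the whole homotopy is compact, for the same reason as above.)
\item[(D2)] The degree is additive under concatenation, and it is $0$ if $\ZZ(W)$ is empty.
\item[(D3)] If $\ZZ(W)$ is a single $T$-orbit, along which $(s,q)\mapsto W_s(q)$ is a submersion, then $\deg W=\pm1$.
\item[(D4)] If $F\in\EE_l$ satisfies $F^{-1}(1)=\{1\}$ and its derivative at $1$ is the identity, then the path $s\mapsto W_s\times F$ in $\EE_{k+l}$ has the same degree as $W$.
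\end{itemize}

\begin{lemma}\label{lemMoves}
The moves \textup{(M1)}, \textup{(M2)} and \textup{(M3)}, applied to a good lift $\wt w$, do not change $|\deg\wt w|$.
\end{lemma}
\begin{proof}
A move (M1) composes $W_\theta(q)$ with a diffeomorphism of the target which fixes $1$ and depends equivariantly on $(\theta,q)$. A move (M2) precomposes $W$ with an equivariant diffeomorphism of $[0,\pi/3]\times M$ which preserves $\theta$ and fixes $[0,\pi/3]\times\{1\}$. Since $[0,\pi/3]\times M$ is connected, in each case the orientation is either preserved everywhere or reversed everywhere. For (M3) use (D4).
\end{proof}

It remains to compare two lifts of one system. They will be joined by a homotopy that need not be regular, so we first strengthen (D1).

\begin{lemma}\label{lemHomotopy}
Let $W^0$ and $W^1$ be homotopic regular paths. If the arguments of $\det D(W^0_s)$ and $\det D(W^1_s)$ have the same total change, then $\deg W^0=\deg W^1$.
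\end{lemma}
\begin{proof}
Let $W^\lambda_s$ be a homotopy and put $D^\lambda_s=D(W^\lambda_s)$. The determinant induces an isomorphism $\pi_1(\GL_k(\C))\to\pi_1(\C^*)$. So there is a continuous family of invertible matrices $E^\lambda_s$ which agrees with $D^\lambda_s$ on the boundary of the parameter rectangle. For $q\in M$, let $\xi(q)\in\C^k$ be the vector of $\jj$-components of $q$, and define
$$V^\lambda_s(q)=W^\lambda_s(q)\cdot\exp\Big(\big((E^\lambda_s-D^\lambda_s)\,\xi(q)\big)\jj\Big),$$
with the product and the exponential taken coordinatewise. This map is equivariant and agrees with $W^\lambda_s$ on $T^k$, and $D(V^\lambda_s)=E^\lambda_s$. On the boundary of the rectangle it equals $W^\lambda_s$. Thus $V$ is a homotopy from $W^0$ to $W^1$ through regular paths, and (D1) applies.
\end{proof}

\begin{proposition}\label{propLifts}
Let $\wt w$ and $\wt v$ be good lifts of the same system, with $\wt w$ normalized. Then $\deg\wt v=\deg\wt w$.
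\end{proposition}
\begin{proof}
Let $W$ and $V$ be the corresponding paths. Since $\wt w$ is normalized, $W_0$ is the identity of $M$.

By Lemma \ref{lemKernel}, each $\wt v_i$ is $\wt w_i$ followed by a product of factors of the form \eqref{eqFactor}. Number all these factors $1,\ldots,L$, in order of appearance. Say that the $l$-th one occurs in $\wt v_{i(l)}$ and is given by $\gamma_l$, $j(l)$ and $\varepsilon_l$. We give each factor its own parameter $\phi\in[0,\pi]$, which plays the role of $3\theta$:
$$\kappa_l(\theta,\phi,q)=\gamma_l(\theta,q)\;q_{j(l)}^{-1}\,e^{\ii\varepsilon_l\phi}\,q_{j(l)}\,e^{-\ii\varepsilon_l\phi}\;\gamma_l(\theta,q)^{-1}.$$
Note that $\kappa_l=1$ if $\phi\in\{0,\pi\}$ or $q\in T^k$. Define $H\colon[0,\pi/3]\times[0,\pi]^L\to\EE_k$ by
$$H(\theta,\phi_1,\ldots,\phi_L)(q)_i=W_\theta(q)_i\prod_{l\,:\,i(l)=i}\kappa_l(\theta,\phi_l,q).$$
The path $V$ is the restriction of $H$ to the diagonal $\phi_1=\cdots=\phi_L=3\theta$ of this box. It is homotopic to the path $V'$ along the edges which raises $\phi_1,\ldots,\phi_L$ from $0$ to $\pi$ one at a time, with $\theta=0$, and then raises $\theta$ to $\pi/3$.

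The last edge of $V'$ is $W$. Consider the $l$-th edge, and write $i$, $j$, $\varepsilon$ for $i(l)$, $j(l)$, $\varepsilon_l$. This edge is the following loop, based at the identity map:
$$\Lambda_\phi(q)=(q_1,\ldots,q_i\,\kappa_l(0,\phi,q),\ldots,q_k).$$
Suppose $\Lambda_\phi(q)=1$. Then $q_p=1$ for all $p\neq i$. If $j\neq i$, this gives $\kappa_l=1$ and so $q_i=1$. If $j=i$, then $\gamma_l(0,q)=q_i^{\,n}$ for some $n$, and
$$q_i\,\kappa_l(0,\phi,q)=q_i^{\,n}\,e^{\ii\varepsilon\phi}\,q_i\,e^{-\ii\varepsilon\phi}\,q_i^{-n}$$
is conjugate to $q_i$. So again $q_i=1$, and the loop has no nontrivial solutions. Moreover
$$D(\Lambda_\phi)=I+(e^{2\ii\varepsilon\phi}-1)\,e_{ij},$$
where $e_{ij}$ is a matrix unit. The determinant is $e^{2\ii\varepsilon\phi}$ if $i=j$, and $1$ otherwise. Therefore $V'$ is regular and, by (D2), $\deg V'=\deg W$.

We now compare the arguments of the determinants. Both $J_{\wt w}(1)$ and $J_{\wt v}(1)$ are the identity, so $\det J_{\wt w}=t^{p}$ and $\det J_{\wt v}=t^{p'}$ for some integers $p$ and $p'$. Let $d$ be the sum of the $\varepsilon_l$ over those $l$ with $i(l)=j(l)$. The argument changes by $2\pi p'/3$ along $V$ and by $2\pi d+2\pi p/3$ along $V'$. If $n_l$ is the total exponent of $u$ in $\gamma_l$, then
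$$J_{\wt v}(t)=J_{\wt w}(t)+\sum_{l=1}^L t^{n_l}(t^{3\varepsilon_l}-1)\,e_{i(l)j(l)}.$$
Differentiating the determinants at $t=1$ gives
$$p'=\tr J_{\wt v}'(1)=\tr J_{\wt w}'(1)+3d=p+3d .$$
So the two changes of argument are equal, and Lemma \ref{lemHomotopy} gives $\deg V=\deg V'=\deg W$.
\end{proof}

\begin{theorem}\label{thmInvariant}
Let $\wt w$ and $\wt w'$ be good lifts of equivalent systems, with $\wt w'$ normalized. Then $|\deg\wt w|=|\deg\wt w'|$.
\end{theorem}
\begin{proof}
Stabilization preserves degrees and normalized lifts. So we may take $\wt v$ as in Lemma \ref{lemLift}. Then $|\deg\wt w|=|\deg\wt v|$ by Lemma \ref{lemMoves}, and $\deg\wt v=\deg\wt w'$ by Proposition \ref{propLifts}.
\end{proof}

\section{Quaternions}\label{secQuat}

We now solve the equation $cba=bc$ on the moduli. Let $R_\theta(q)=r(e^{\ii\theta},q)$ be the path of the lift $\wt r^{(1)}$.

\begin{proposition}\label{propOne}
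The set $\ZZ(R)$ is a single $T$-orbit, lying over $\theta=\pi/5$, and $(\theta,q)\mapsto R_\theta(q)$ is a submersion along it. Hence $\deg R=\pm1$.
\end{proposition}
\begin{proof}
Let $0<\theta<\pi/3$ and $t=e^{2\ii\theta}$. Each $T$-orbit in $S^3-T$ contains exactly one point $q=z+\xi\jj$ with $\xi$ real and positive, and $\xi^2=\rho$ where $\rho=1-|z|^2$. So $(\theta,z)$, with $|z|<1$, are coordinates on the space of orbits. We have
$$a=z+\xi\jj,\qquad b=z+t\xi\jj,\qquad c=z+t^2\xi\jj .$$
From the rule $(z+\eta\jj)(z'+\eta'\jj)=(zz'-\eta\bar\eta')+(z\eta'+\eta\bar z')\jj$ we obtain
\begin{align*}
bc&=(z^2-\rho t^{-1})+\xi(t^2z+t\bar z)\jj,\\
cb&=(z^2-\rho t)+\xi(tz+t^2\bar z)\jj,\\
cba&=(z^3-2\rho tz-\rho t^2\bar z)+\xi(z^2-\rho t+t|z|^2+t^2\bar z^2)\jj .
\end{align*}
Thus $bc\,(R_\theta(q)-1)=cba-bc=P+t\xi Q\jj$, where
\begin{align*}
P&=z^3-2\rho tz-\rho t^2\bar z-z^2+\rho t^{-1},\\
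Q&=t^{-1}z^2+2|z|^2+t\bar z^2-1-tz-\bar z .
\end{align*}

Put $\mu=2\re(e^{-\ii\theta}z)$ and $\nu=2\re(e^{\ii\theta}z)$. Since $\sin2\theta\neq0$, the triple $(\theta,\mu,\nu)$ is another system of coordinates. In these coordinates
\begin{equation}\label{eqQ}
Q=\mu^2-1-e^{\ii\theta}\nu .
\end{equation}
As $e^{\ii\theta}$ is not real, $Q=0$ if and only if $\nu=0$ and $\mu=\delta$ with $\delta=\pm1$. This means that
$$z=\frac{\delta\,\ii\,e^{-\ii\theta}}{2\sin2\theta}=\frac{\delta\,e^{-\ii\theta}}{t^{-1}-t}.$$
For this $z$ we have $\bar z=-tz$, $z^2=-t^{-1}|z|^2$ and $|z|^2=-t^2/(1-t^2)^2$. The first two identities give
$$P=t^{-1}\big(1-z\,(|z|^2+2\rho t^2-\rho t^4)\big),$$
and the third gives
$$|z|^2+2\rho t^2-\rho t^4=1-\rho(1-t^2)^2=t^2-t^4=t^3(t^{-1}-t).$$
Therefore, along the curve $\mu=\delta$, $\nu=0$,
\begin{equation}\label{eqP}
P=t^{-1}\big(1-\delta\,e^{5\ii\theta}\big).
\end{equation}
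For $0<\theta<\pi/3$ this vanishes only when $\theta=\pi/5$ and $\delta=-1$. There $|z|=1/(2\sin(2\pi/5))<1$, so we do get a point of the orbit space. This proves that $\ZZ(R)$ is one orbit.

Finally, suppose that a tangent vector $(\dot\theta,\dot\mu,\dot\nu)$ at this point is killed by the derivative of $R$. Then it is killed by the derivatives of $P$ and $Q$. By \eqref{eqQ} we have $2\delta\dot\mu-e^{\ii\theta}\dot\nu=0$, so $\dot\mu=\dot\nu=0$. By \eqref{eqP} we then have $-5\ii t^{-1}\dot\theta=0$. So the derivative of $R$ is injective on the $3$-dimensional slice $\xi>0$, and hence it maps onto the tangent space of $S^3$. Now apply (D3).
\end{proof}

\begin{remark}
At the solution, $u$ and $y$ act on $\R^3$ as rotations of order $5$ about two different vertex axes of a regular icosahedron. So the obstruction is a representation onto $A_5\subset\mathrm{SO}(3)$.
\end{remark}

\begin{corollary}\label{corWedge}
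For every $m\geq0$ we have $|\deg\wt r^{(m)}|=m$.
\end{corollary}
\begin{proof}
Consider the family $R_{\theta_1}\times\cdots\times R_{\theta_m}$ over the cube $[0,\pi/3]^m$. Each of these maps has the identity as its derivative at $1$. The path of $\wt r^{(m)}$ is the restriction of the family to the diagonal. By (D1), we may replace it by the path along the edges which raises $\theta_1,\ldots,\theta_m$ one at a time. The $i$-th edge is the product of the path $R$, in the $i$-th coordinate, with copies of the maps $R_0$ and $R_{\pi/3}$. Reordering the coordinates changes the orientations of source and target by the same sign, so it does not affect the degree. By (D4) every edge has degree $\deg R$, and by (D2) the total is $m\deg R$.
\end{proof}

\section{Group actions on contractible $2$-complexes}\label{secFinal}

\begin{theorem}\label{thmMain}
\statementMain
\end{theorem}
\begin{proof}
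By Lemma \ref{lemTrivial}, $X_m=X(r^{(m)})$ is contractible. The only nonzero differential of $C_*(X_m,*)$ is the identity matrix over $\Z C$. So $X_m$ is $C$-simple homotopy equivalent to a point, by Theorem \ref{thmIllman}.

Suppose that $X_m$ and $X_{m'}$ are related by an equivariant $3$-deformation. By Proposition \ref{propReduction}, the systems $r^{(m)}$ and $r^{(m')}$ are equivalent. Theorem \ref{thmInvariant} and Corollary \ref{corWedge} then give $m=m'$. The last assertion is the case $m=1$, $m'=0$.
\end{proof}

\begin{corollary}\label{corRel}
\statementRel
\end{corollary}
\begin{proof}
Let $K_m$ be the presentation complex of
$$\langle u,y_1,\ldots,y_m\mid u^3,\ r(u,y_1),\ldots,r(u,y_m)\rangle .$$
Then $K_0=A$, and we take $K=K_1$. By Lemma \ref{lemTrivial}, the inclusion $A\hookrightarrow K_m$ is an isomorphism on fundamental groups. The relative chain complex of the universal covers is given by the identity matrix, so the inclusion is a simple homotopy equivalence.

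Consider a $3$-deformation from $K_m$ to $K_{m'}$ relative to $A$. Every complex $L$ in it has fundamental group $\pi_1(A)=C$. Let $\wt A\subset\wt L$ be the universal covers. The quotients $\wt L/\wt A$ form an equivariant $3$-deformation from $X_m$ to $X_{m'}$. By Theorem \ref{thmMain}, $m=m'$.
\end{proof}

\begin{corollary}\label{corGroups}
\statementGroups
\end{corollary}
\begin{proof}
Let $G$ be such a group and identify $C$ with the subgroup generated by the given element. The normalizer $N_G(C)$ then centralizes $C$. Let $Y$ be obtained from $G\times_CX$ by identifying all its vertices. This is a wedge of copies of $X$ indexed by $G/C$, and $G$ acts freely away from the vertex. The differential of $C_*(Y,*)$ is the identity of $\Z G$, so $Y$ is $G$-simple homotopy equivalent to a point by Theorem \ref{thmIllman}.

As a $C$-complex, $Y$ is the wedge of $X_m$, where $m=[N_G(C):C]\geq1$, with some triples of copies of $X$ that are permuted freely. Each triple contributes three new generators $a',b',c'$ and the three entries
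$$[c',b']\,a',\qquad [a',c']\,b',\qquad [b',a']\,c',$$
which do not involve $u$. These words define a map $F\in\EE_3$ whose derivative at $1$ is the identity, and $F^{-1}(1)=\{1\}$ by Lemma \ref{lemTrivial}. By (D4) and Corollary \ref{corWedge}, a system of $Y$ has a good lift of degree $\pm m\neq0$. By Theorem \ref{thmInvariant} it is not equivalent to the empty system. So, by Proposition \ref{propReduction}, $Y$ admits no $C$-equivariant $3$-deformation to a point. Hence it admits no $G$-equivariant one.
\end{proof}

\begin{remark}
The symmetry is essential to the count. It supplies the parameter $\theta$ and reduces the conjugation action from $S^3$ to a circle, which leaves $3k$ equations on a space of dimension $3k$. For a balanced presentation without symmetry there are $3k$ equations on a space of conjugacy classes of dimension $3k-3$. This is why the argument says nothing about the case $G=1$ of Conjecture \ref{conjEq}.
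\end{remark}

\end{document}
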